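\documentclass[10pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}\newcommand\HH{\mathbb H}
\newcommand\cA{\mathcal A}\newcommand\cM{\mathcal M}\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}\newcommand\cT{\mathcal T}
\newcommand\Kum{\mathrm{Kum}}\newcommand\rk{\operatorname{rk}}
\newcommand\End{\operatorname{End}}\newcommand\ord{\operatorname{ord}}

\begin{document}
\title{Irreducible symplectic manifolds with the Beauville lattice\\ of a generalized Kummer variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
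We prove that an irreducible symplectic manifold of dimension $2n\ge 6$ whose Beauville lattice is that of the generalized Kummer variety $\Kum_n$ is a deformation of $\Kum_n$. Nothing is assumed about the Fujiki constant or the rest of the cohomology. More generally, if $b_2\ge5$ and the lattice has an isotropic vector of divisibility one, then its discriminant group has exponent at most $2n+2$, with equality only for deformations of $\Kum_n$.
\end{abstract}

\section{Introduction}

By a theorem of Kodaira there is only one deformation class of $K3$ surfaces. In higher dimensions the known irreducible symplectic manifolds are the deformations of Beauville's $2n$-folds $(K3)^{[n]}$ and $\Kum_n$ \cite{Be} and of two examples of O'Grady. One would like to recognize them from their $2$-cohomology. Two such $2n$-folds are \emph{numerically equivalent} if their groups $H^2(\,\cdot\,;\ZZ)$, equipped with $\alpha\mapsto\int\alpha^{2n}$, are isomorphic. O'Grady \cite{OG} showed that a numerical $(K3)^{[2]}$ deforms to a double sextic or to a $4$-fold birational to a hypersurface of degree at most $12$. Debarre, Huybrechts, Macr\`\i\ and Voisin \cite{DHMV} proved that it deforms to $(K3)^{[2]}$, as he had conjectured. Fu, Wang and Zheng \cite{FWZ1,FWZ2,FWZ3} proved that $b_2=23$ characterizes deformations of $(K3)^{[n]}$ for $n=2$, $n=3$ and $n\ge10$. (A classification of $4$-folds with $b_2\ge5$ has also been claimed, see the Note in \cite{FWZ1}.)

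We solve O'Grady's problem for the Kummer series in all dimensions $2n\ge6$, using only a small part of the numerical data. Let $(,)$ be Beauville's form and let $D(X):=H^2(X;\ZZ)^\vee/H^2(X;\ZZ)$ be its discriminant group.

\begin{thm}\label{main}
Let $X$ be an irreducible symplectic manifold of dimension $2n\ge6$ with $b_2(X)\ge5$. Suppose that there are $\eta,\mu\in H^2(X;\ZZ)$ with
\begin{equation}\label{hyp}
(\eta,\eta)=0,\qquad(\eta,\mu)=1,
\end{equation}
and that the exponent $e$ of $D(X)$ is at least $7$. Then $D(X)$ is cyclic and one of the following holds:
\begin{itemize}
\item[(1)] $X$ is a deformation of $\Kum_n$, and so $e=2n+2$.
\item[(2)] $e$ divides $2n-2$ and $b_2(X)\le23$. If $b_2(X)=23$ then $X$ is a deformation of $(K3)^{[n]}$.
\end{itemize}
\end{thm}

The lattices of $\Kum_n$ and $(K3)^{[n]}$ are $U^{\oplus3}\oplus(-2n-2)$ and $U^{\oplus3}\oplus(-E_8)^{\oplus2}\oplus(2-2n)$. When $b_2\ne6$ numerical equivalence preserves Beauville's form \cite[\S2.1]{OG}. Hence we get the following.

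\begin{crl}\label{cor}
Let $X$ be an irreducible symplectic manifold of dimension $2n\ge6$.
\begin{itemize}
\item[(1)] If $H^2(X;\ZZ)\cong U^{\oplus3}\oplus(-2n-2)$, in particular if $X$ is numerically equivalent to $\Kum_n$, then $X$ is a deformation of $\Kum_n$.
\item[(2)] If $n\ge5$ and $X$ has the Beauville lattice of $(K3)^{[n]}$, then $X$ is a deformation of $(K3)^{[n]}$.
\item[(3)] If $b_2(X)\ge5$ and (\ref{hyp}) has a solution, then $D(X)$ has exponent at most $2n+2$. Equality holds exactly for the deformations of $\Kum_n$.
\end{itemize}
\end{crl}

Here is the plan of the proof. We deform $X$ so that $\eta$ defines a Lagrangian fibration $X\to\PP^n$. Over a line of the base, the part of the $2$-cohomology that varies with the line is a representation $\Lambda$ of a finite group $\Gamma$. We show that $D(X)$ is a subquotient of the coinvariants of a lattice in $\Lambda$. Lines tangent to the discriminant give a root system in $\Lambda$, and $e\ge7$ forces it to be of type $A_{N-1}$ with $e\mid N$. The corresponding $N$-sheeted cover of the Grassmannian comes from a surface of degree $N$ in the dual projective space. This is a $K3$ or abelian surface, and in the cases listed in the theorem $X$ is birational to a moduli space of sheaves on it.

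The framework is that of Fu, Wang and Zheng. The representation $\Lambda$, the roots coming from tangent lines, the evaluation of sections at a point and the reconstruction of a surface are in \cite{FWZ3}, where they are set up for $n\ge6$ and applied to $b_2\ge23$, $n\ge10$. The integral cohomology over a line is studied for $n=2,3$ in \cite{FWZ1,FWZ2}. Earlier reconstructions of a surface from a fibration are due to Sawon \cite{Sa}, and the use of the Radon transform for this purpose is also discussed in \cite{JS}. We prove the parts of this framework that we need, because our range of $n$ and $b_2$ is different. What we add is the link with $D(X)$ (Proposition~(\ref{coinv})), an analysis of $\Gamma$ valid for all $n\ge3$ with no need for large $b_2$ (Section~(\ref{group})), and the case of an abelian surface.

The theorem falls short of a classification. It says nothing when $e\le6$, so it does not cover O'Grady's two examples, and we have not proved the following.

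\begin{cnj}
In Item~(2) of Theorem~(\ref{main}) one always has $b_2(X)=23$.
\end{cnj}

\noindent{\bf Notation:} $P:=\PP^n$, $P^\vee$ is the dual space, and $G$ is the Grassmannian of lines in $P$. We let $G_p\cong\PP^{n-1}$ be the set of lines through $p$. The symplectic form of $X$ is $\sigma$. Intersection cohomology is indexed like ordinary cohomology, and Tate twists are omitted.

\section{Preliminaries}

\subsection{Lagrangian fibrations}\label{facts}

Let $X$ be a projective irreducible symplectic $2n$-fold. We use the following results.

\begin{itemize}
\item[(F1)] A non-zero nef isotropic class is semiample and defines a Lagrangian fibration \cite{EM,OA1}. Its base is $\PP^n$ \cite{OA2,Li}.
\item[(F2)] Let $f\colon X\to P$ be such a fibration. It is flat, all components of its fibers are Lagrangian, and $R^if_*\cO_X\cong\Omega_P^i$. Restriction of $H^2(X;\QQ)$ to a smooth fiber has kernel $c_1(f^*\cO(1))^\perp$ \cite{Ma}.
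\item[(F3)] The class $c_1(f^*\cO(1))$ is primitive. If $X$ has Picard number $2$, the fiber over a general point of any component of the discriminant divisor $\Delta$ is reduced, of type $I_k$ $(k\ge1)$, $II$, $III$ or $IV$ \cite[Cor.~1.2, Rem.~3.5]{KOS}.
\item[(F4)] Such fibers are described in \cite{HO,Ki}. A fiber of type $I_k$ is a cycle of $k$ $\PP^1$-bundles over an abelian variety of dimension $n-1$. In the other types it is a free finite quotient of the product of a Kodaira curve and such an abelian variety. The Hamiltonian flows of $f$ act transitively on each component of the smooth locus and of the singular locus of the fiber, and the latter components are abelian varieties. In type $I_k$ the local monodromy $\rho$ on $H^1$ is unipotent with $\rk(\rho-1)=1$. In types $II,III,IV$ it has order $6,4,3$ and $\rk(\rho-1)=2$.
\end{itemize}

We call the irreducible rational curves in these fibers \emph{rulings}. By (F4), a $\QQ$-combination of the components of such a fiber that has degree zero on all rulings is a multiple of the fiber.

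\subsection{The Radon transform}\label{radon}

Let $K$ be the intersection complex of an absolutely irreducible polarizable variation of Hodge structure on a locally closed subvariety of $\PP^k$, and assume that $K$ is not constant on $\PP^k$. Pull $K$ back to the point-hyperplane incidence variety and push it forward to the dual space. By the decomposition theorem and Brylinski's theorem \cite[\S5]{Br}, the result is the direct sum of shifted constant sheaves and of one shifted non-constant perverse sheaf, which is simple over $\CC$.

\section{The deformation}

From now on $X$ satisfies the hypotheses of Theorem~(\ref{main}). The lattice $\ZZ\eta\oplus\ZZ\mu$ is unimodular. Its orthogonal complement $T$ has rank $b_2-2\ge3$, and $T^\vee/T\cong D(X)$.

\begin{prp}\label{deform}
After deforming $X$, and possibly changing the signs of $\eta$ and $\mu$, the following hold:
\begin{itemize}
\item[(1)] The period of $X$ is very general in $T_\CC$. In particular $NS(X)=\ZZ\eta\oplus\ZZ\mu$, $X$ is projective, and the only Hodge endomorphisms of $T_\QQ$ are scalars.
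\item[(2)] There is a Lagrangian fibration $f\colon X\to P$ with $c_1(f^*\cO(1))=\eta$.
\item[(3)] The preimage of each component of $\Delta$ is irreducible.
\item[(4)] $T_\QQ$ restricts to zero on every fiber of $f$.
\end{itemize}
\end{prp}

\begin{proof}
Item~(1) follows from surjectivity of the period map and the projectivity criterion \cite{Hu}. The classes defining walls of K\"ahler chambers have bounded square, and each chamber is the K\"ahler cone of a deformation of $X$ with the same period \cite{AV}. Since $NS(X)$ represents each non-zero integer finitely many times, there are finitely many chambers. Thus we may assume that $\eta$ is nef, and (F1), (F3) give Item~(2).

The class of a vertical prime divisor lies in $NS(X)\cap\eta^\perp=\ZZ\eta$. Such a divisor has degree zero on all vertical curves, so it contains every fiber that it meets. This is Item~(3). Finally $\sigma$ vanishes on a resolution of any fiber and $T_\QQ$ is simple, so $T_\QQ$ restricts to zero on that resolution. By strictness of weights it restricts to zero on the fiber.
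\end{proof}

Let $V_\ZZ$ be the local system with fibers $H^1(X_p;\ZZ)$, and $V:=V_\ZZ\otimes\QQ$. The class $\mu$ restricts to a polarization $\theta$ of $X_p$, which we also view as a map $\theta\colon V_\ZZ^\vee\to V_\ZZ$. By the global invariant cycle theorem and (F2), $V$ has no invariants and the invariants of $\bigwedge^2V$ are spanned by $\theta$. Let $\cA=T^*P/V_\ZZ^\vee$ be the abelian scheme of translations of the smooth fibers. For a general line $\ell\subset P$ let $X_\ell:=f^{-1}\ell$, a smooth variety.

\begin{lmm}\label{integral}
\begin{itemize}
\item[(1)] A class in $H^2(X;\QQ)$ whose restriction to $X_\ell$ is integral is itself integral.
\item[(2)] $V_\ZZ^\vee$ is generated by the saturations of the subgroups $(\rho-1)V^\vee_\ZZ$, where $\rho$ runs over all local monodromies at general points of $\Delta$.
\end{itemize}
\end{lmm}

\begin{proof}
(Compare \cite[\S4]{FWZ1}.) Use coefficients $\QQ/\ZZ$ and let $R^i:=R^if_*(\QQ/\ZZ)$. Remove from $P$ a closed subset of codimension at least $2$, so that on the complement $P^0$ the divisor $\Delta$ is smooth and the $R^i$ are locally constant on $\Delta$ and off $\Delta$. This changes neither $H^{\le2}(P)$ nor $H^{\le2}(X)$. The fibers over $\Delta\cap P^0$ may be assumed reduced. Hence $f$ has local sections there, and the stalks of $R^1$ inject in the nearby stalks.

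The line $\ell$ meets every stratum, and $\pi_1(\ell\setminus\Delta)\to\pi_1(P\setminus\Delta)$ is onto. Therefore restriction from $P^0$ to $\ell$ is injective on $H^0(R^2)$, and every section over $\ell$ of $R^1$, or of an $R^1$-torsor, extends uniquely to $P^0$. Thus restriction is bijective on $H^0(R^1)$ and injective on $H^1(R^1)$. It is bijective on $H^2(R^0)$. Comparing Leray spectral sequences we get that $H^2(X;\QQ/\ZZ)\to H^2(X_\ell;\QQ/\ZZ)$ is injective. This proves Item~(1).

Since $\eta$ is primitive and $X$ is simply connected, the same spectral sequence gives $H^0(P^0,R^1)=0$. By the local invariant cycle theorem, a character of $V_\ZZ^\vee$ killing all the saturations in Item~(2) is a section of $R^1$. So it is trivial.
\end{proof}

\section{Lines in the base}

\subsection{The variable cohomology}

Let $j\colon\ell^0:=\ell\setminus\Delta\hookrightarrow\ell$ and $X_\ell^0:=f^{-1}\ell^0$. Set
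$$\HH_\ell:=H^1(\ell,j_*V)=\operatorname{Im}\big(H^1_c(\ell^0,V)\to H^1(\ell^0,V)\big)\subset H^2(X^0_\ell;\QQ).$$
This is a Hodge structure of weight $2$ and a subquotient of $H^2(X_\ell;\QQ)$. It is polarized by the form $\langle,\rangle$ obtained from cup product and $\theta^{-1}$.

By Item~(4) of Proposition~(\ref{deform}), restriction maps $T_\QQ$ to $\HH_\ell$. With a suitable choice of sign, Fujiki's relation gives
\begin{equation}\label{isom}
\langle t,t'\rangle=n\,\frac{\int_Xt\,t'\eta^{n-1}\mu^{n-1}}{\int_X\eta^n\mu^n}=\frac{(t,t')}{(\eta,\mu)}=(t,t'),\qquad t,t'\in T.
\end{equation}
Hence $\HH_\ell=T_\QQ\oplus\Lambda$, where $\Lambda$ is the orthogonal complement. We have $\Omega^1_P|_\ell\cong\cO(-2)\oplus\cO(-1)^{n-1}$, so (F2) gives $h^2(\cO_{X_\ell})=1$. Thus $\Lambda$ is of type $(1,1)$ and $\langle,\rangle$ is definite on it. As $\ell$ moves among the lines transverse to $\Delta$, the space $T_\QQ$ is constant and $\Lambda$ has a \emph{finite} monodromy group $\Gamma$.

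\subsection{The discriminant group}

Let $I\subset\ZZ[\Gamma]$ be the augmentation ideal.

\begin{prp}\label{coinv}
There is a $\Gamma$-invariant lattice $L\subset\Lambda$ of maximal rank such that $D(X)$ is a subquotient of $L/IL$. In particular $\Lambda\ne0$.
\end{prp}

\begin{proof}
Let $\cN\subset\HH_\ell$ be the image of $H^1_c(\ell^0,V_\ZZ)$, and let $\cM\subset\HH_\ell$ be the set of elements that come, via $\theta$, from $H^1(\ell^0,V_\ZZ^\vee)$. These lattices are monodromy invariant, and they are dual to each other by Poincar\'e duality. We claim that
\begin{equation}\label{both}
\cN\cap T_\QQ\subset T,\qquad\cM\cap T_\QQ\subset T.
\end{equation}
Let $t$ lie in either intersection. It suffices to find $x\in H^2(X_\ell;\ZZ)$ which agrees with $t$ on $X_\ell^0$ and has degree zero on all rulings. Indeed $x-t$ is then a combination of components of fibers with degree zero on all rulings, so $x=t+c\eta$ with $c\in\QQ$. By Lemma~(\ref{integral}) the class $t+c\eta$ is integral on $X$, and hence $t\in T$.

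If $t\in\cN$ we lift it to $H^2_c(X^0_\ell;\ZZ)$ and extend by zero. Now let $t=\theta(a)\in\cM$. The class $a$ is torsion near each puncture. So it is represented by a $C^\infty$ section of $\cA$ over $\ell^0$ that is a flat torsion section near each puncture. Let $\tau$ be translation by this section.

Near a singular fiber $\tau$ is bimeromorphic. The canonical bundle is trivial there, so $\tau$ and $\tau^{-1}$ are open immersions wherever they are defined, and if one of them is not regular then the indeterminacy locus of the other contains a rational curve. These loci have dimension at most $n-1$ and are invariant under the Hamiltonian flows. By (F4) they are disjoint unions of abelian varieties. Hence they are empty, and $\tau$ extends to a diffeomorphism of $X_\ell$, holomorphic near the singular fibers. The class $x:=\pm(\tau^*\mu-\mu)$, with the appropriate sign, agrees with $\theta(a)$ on $X^0_\ell$. By Item~(3) of Proposition~(\ref{deform}), $\mu$ has the same degree on all rulings of a given fiber. So $x$ has degree zero on rulings. This proves (\ref{both}).

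Let $\pi_T,\pi_\Lambda$ be the orthogonal projections and $L:=\pi_\Lambda\cM$. The lattice $\pi_T\cM$ is dual to $\cN\cap T_\QQ$. Hence (\ref{isom}) and (\ref{both}) give
$$\cM\cap T_\QQ\subset T\subset T^\vee\subset\pi_T\cM.$$
The rule $\pi_\Lambda(y)\mapsto\pi_T(y)$ defines a surjection $L\to\pi_T\cM/(\cM\cap T_\QQ)$. It kills $IL$ because monodromy is trivial on $T$.
\end{proof}

\subsection{Irreducibility}

\begin{prp}\label{irred}
\begin{itemize}
\item[(1)] $IH^1(P,V)=T_\QQ$, and this is the invariant part of $\HH_\ell$.
\item[(2)] $V$ and $\Lambda$ are absolutely irreducible.
\item[(3)] $\Gamma$ is also the monodromy group of $\Lambda$ over the lines through a general point, and over the lines in a general plane.
\end{itemize}
\end{prp}

\begin{proof}
(1): By the Lefschetz and invariant cycle theorems, $IH^1(P,V)$ injects in $\HH_\ell$ with image the invariant part, which contains $T_\QQ$. By the decomposition theorem $H^2(X;\QQ)$ contains $H^2(P;\QQ)\oplus IH^1(P,V)\oplus\QQ\theta$. So $\dim IH^1(P,V)\le b_2-2$.

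(2): The isotypic components of $V$ are subvariations, and each gives an invariant in $\bigwedge^2V$. So there is only one, and $\End(V)$ is a simple algebra. It carries a Hodge structure of weight $0$ and acts compatibly on $\HH_\ell$, $T_\QQ$ and $\Lambda$. The action on $\Lambda\neq0$ is faithful and $\Lambda$ is of type $(1,1)$, so $\End(V)$ is of type $(0,0)$. It therefore acts on $T_\QQ$ by Hodge endomorphisms, and $\End(V)=\QQ$. The assertion on $\Lambda$ follows from Subsection~(\ref{radon}), applied to the restriction of $V$ to a general plane.

(3): Let $\widetilde G\to G$ be the Galois cover with group $\Gamma$. Let $\widetilde P\to P$ be the Stein factorization of the map from the universal line over $\widetilde G$ to $P$. A general line of $P$ lifts to $\widetilde P$, while its preimage is irreducible by Bertini's theorem. So $\widetilde P=P$, and the preimage of $G_p$ in $\widetilde G$ is irreducible for general $p$. By Bertini's theorem again, so is the preimage of a general line of $G_p$, which is a pencil of lines in a general plane.
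\end{proof}

\section{The group $\Gamma$}\label{group}

The goal of this section is the following result.

\begin{prp}\label{typeA}
There is a multiple $N$ of $e$ such that $\Gamma\subset S_N$ and $\Lambda$ is the standard representation of dimension $N-1$. The group $D(X)$ is cyclic.
\end{prp}

\subsection{The discriminant is not a union of hyperplanes}

\begin{lmm}\label{nonlinear}
Some component of $\Delta$ has degree at least $2$.
\end{lmm}

\begin{proof}
Contraction with $\sigma$ gives an isomorphism $\alpha\colon T_P\to V^{1,0}$ over the smooth locus. Consider the Donagi--Markman cubic \cite{DM}
$$c(v_1,v_2,v_3):=\theta^{-1}\big(\nabla_{v_1}\alpha(v_2),\alpha(v_3)\big).$$
It is a rational tensor, regular off $\Delta$. It is non-zero, for otherwise $V^{1,0}$ would be flat, contradicting Proposition~(\ref{irred}). Evaluating $c$ on three suitable constant vector fields of $\CC^{n+1}$, we get a non-zero rational function $F$ on $\CC^{n+1}$, homogeneous of degree $-3$. We claim that
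\begin{equation}\label{order}
\ord_xF\ge-2\quad\text{for all }x\ne0.
\end{equation}
Blow up the point $[x]\in P$, and let $t$ be an equation of the exceptional divisor $E$ near its generic point. Pass to a semistable model after a base change $t=s^k$. The components of the reduced divisor $\{s=0\}$ in the total space map to a fiber of $f$, so $\sigma$ pulls back to zero on each of them. Hence $\sigma/s$ is a logarithmic form. It follows that $\alpha$ maps logarithmic vector fields to $s\overline V$, where $\overline V$ is the canonical extension. Logarithmic vector fields preserve $s\overline V$, and $\theta^{-1}$ is regular on $\overline V$. If $v$ is a vector field regular at $[x]$, then $tv$ is logarithmic along $E$. Thus $t^3F$ vanishes along $E$, and this is (\ref{order}).

On the other hand, let $F\ne0$ be homogeneous of degree $-k<0$ on a vector space of dimension greater than $k$, with poles only along hyperplanes. We show by induction on $k$ that $\ord_xF\le-k$ for some $x\ne0$. Choose a hyperplane $\{u=0\}$ along which $F$ has a pole, of order $m\ge1$, and let $F_1$ be the restriction of $u^mF$ to it. At a point $x$ of the hyperplane, restriction can only increase the order of the numerator and does not change the order of the linear factors of the denominator. So $\ord_xF\le\ord_xF_1-m$. If $m\ge k$ take $x$ general. Otherwise apply the inductive hypothesis to $F_1$.

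Since $n+1>3$, this contradicts (\ref{order}) if all components of $\Delta$ are hyperplanes.
\end{proof}

\subsection{Reflections}

Let $W$ be the group generated by the orthogonal reflections $r$ of $\Lambda$ such that $(r-1)L\subset IL$. It preserves $L$ and $IL$, so it is finite. It is normalized by $\Gamma$.

\begin{lmm}\label{tangent}
Let $g\in\Gamma$ be the local monodromy around the divisor of lines tangent to a non-linear component of $\Delta$. Then $1\ne g\in W$.
\end{lmm}

\begin{proof}
The element $g$ is induced by a half twist exchanging two punctures of $\ell^0$ with the same local monodromy $\rho$. Represent classes in $\HH_\ell$ by cocycles, and let $u_1,u_2\in(\rho-1)V$ be the values on the two corresponding loops. Up to replacing $g$ by its inverse, the twist is
$$(u_1,u_2)\mapsto(u_1,u_2)+(\rho w,-w),\qquad w=u_2-u_1,$$
and the other values do not change. On the space of cocycles $(\rho w,-w,0,\dots,0)$, $w\in(\rho-1)V$, it acts by $w\mapsto-\rho w$. By (F4), $-\rho$ has no fixed vectors, while coboundaries are fixed by the twist. Hence $\Phi:=(g-1)\Lambda$ is isomorphic to $(\rho-1)V$, with $g$ acting as $-\rho$.

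In type $I_k$ we get that $g$ is a reflection, and clearly $(g-1)L\subset IL$. In the other types $g$ is a rotation of the plane $\Phi$ of order $3$, $4$ or $6$. The projection of $L$ to $\Phi$ can then be identified with $\ZZ[\zeta]$, with $g$ acting as the root of unity $\zeta$. Let $r$ be complex conjugation on $\Phi$ and the identity on $\Phi^\perp$. Since $\bar z\equiv z\equiv\zeta\bar z$ modulo $\zeta-1$, both $(r-1)L$ and $(gr-1)L$ lie in $(g-1)L\subset IL$. So the reflections $r$ and $gr$ belong to $W$, and so does $g$.
\end{proof}

By the last two lemmas $W\ne1$. The generators $\pm\alpha_r$ of the groups $(r-1)L$, with $r$ as in the definition of $W$, form a reduced crystallographic root system $R$, stable under $\Gamma$. Since $\Lambda$ is irreducible, $R$ spans it and $\Gamma$ permutes transitively the irreducible components of $R$. Let $k$ be their number. If $Q(R)$ and $P(R)$ are the root and weight lattices, then
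\begin{equation}\label{sandwich}
Q(R)\subset IL\subset L\subset P(R).
\end{equation}
By Proposition~(\ref{coinv}), $e$ divides the exponent of $P(R)/Q(R)$. This exponent is at most $4$ unless the components have type $A$. Therefore
$$R=A_{N-1}^{\oplus k},\qquad e\mid N,\qquad N\ge7.$$

\subsection{The root system is irreducible}

Every $\gamma\in\Gamma$ is a $k\times k$ block matrix with one non-zero block in each row and column, of the form $\pm w$ with $w\in S_N$. Keeping only the signs we get a signed permutation matrix $\bar\gamma$, and $\gamma\mapsto\bar\gamma$ is a homomorphism which is trivial on $\Gamma\cap W$. Let $\Theta_\gamma\subset\QQ^k$ be spanned by the vectors $(\bar\gamma-1)e_b$, where $b$ runs over the indices moved by $\gamma$.

\begin{clm}\label{blocks}
If $\rk\big((\gamma'-1)(\gamma-1)\big)\le2$, then $\bar\gamma'$ fixes $\Theta_\gamma$ pointwise.
\end{clm}

\begin{proof}
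Let $b$ be moved by $\gamma$. In column $b$ of $\gamma'\gamma-\gamma'-\gamma+1$ the first two terms lie in different rows, and so do the last two. So a non-zero entry in column $b$ of $(\bar\gamma'-1)(\bar\gamma-1)$ comes from a block $\pm w$ or $\pm(w+w')$. The rank of $w+w'$ is $N-1$ minus the number of cycles of even length of $w^{-1}w'$. Hence either block has rank at least $N/2-1>2$, a contradiction.
\end{proof}

Let $\Pi\subset P$ be a general plane. For $x\in\Pi$ let $x^\vee\subset\Pi^\vee$ be the dual line. By Lemma~(\ref{tangent}), $\gamma\mapsto\bar\gamma$ defines a local system $\Theta$ of rank $k$ on the complement in $\Pi^\vee$ of the lines $x^\vee$, where $x$ runs over the singular points of $\Delta\cap\Pi$.

\begin{clm}\label{local}
Let $h\subset\Pi$ be a line and let $x_1,\dots,x_m$ be the singular points of $\Delta\cap\Pi$ on $h$. There are $\gamma_1,\dots,\gamma_m\in\Gamma$ such that the $\bar\gamma_i$ are monodromies around the $x_i^\vee$ generating the local monodromy of $\Theta$ at $h\in\Pi^\vee$, and
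$$\rk\big((\gamma_{i'}-1)(\gamma_i-1)\big)\le2\qquad(i\ne i').$$
\end{clm}

\begin{proof}
Let $\Sigma\subset h$ be the finite set where $h$ meets the components of $\Delta\cap\Pi$ other than $h$. Choose affine coordinates with $h=\{w=0\}$ and $\Sigma$ in the affine part. For small $c\ne0$ consider the lines $\ell_y=\{w=c(z-y)\}$, identified with $h$ by means of $z$. If $y$ stays in a compact set disjoint from $\Sigma$, then $\ell_y$ is transverse to $\Delta$. It meets $\Delta$ at points close to $\Sigma$ and, if $h\subset\Delta$, at $z=y$.

Choose a base point $y_0$ and open discs $B_i\subset h$ containing $y_0$, with $B_i\cap\Sigma=\{x_i\}$, which overlap only in a small neighborhood of $y_0$. Let $\gamma_i$ be the monodromy as $y$ goes once around $x_i$ within $B_i$. The $\bar\gamma_i$ generate the local monodromy of $\Theta$, because the $\ell_y$ form a line in $\Pi^\vee$ passing close to $h$ and meeting $x_i^\vee$ at $y=x_i$.

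Outside $B_i$ the family of punctured curves with local system $V$ extends over the disc bounded by the loop. Hence $(\gamma_i-1)\Lambda$ lies in the image of $H^1_c(B_i,j_*V)$. Removing the neighborhood of $y_0$ from $B_i$ gives a disc $B_i'$ disjoint from $B_{i'}$, and removes at most one puncture. By (F4) the cokernel of $H^1_c(B'_i,j_*V)\to H^1_c(B_i,j_*V)$ has dimension at most $2$. Classes with disjoint supports are orthogonal, so the pairing between $(\gamma_i-1)\Lambda$ and $(\gamma_{i'}-1)\Lambda$ has rank at most $2$. Since the $\gamma_i$ are isometries of a definite form, this is the stated inequality.
\end{proof}

\noindent{\bf Proof of Proposition~(\ref{typeA}).}
Suppose that $k>1$. By Item~(3) of Proposition~(\ref{irred}), the monodromy $\gamma$ around some line $x^\vee$ moves an index, so that $\Theta_\gamma\ne0$. Away from the crossings with other lines, the loop around $x^\vee$ is central in the fundamental group of a punctured tubular neighborhood of $x^\vee$. So $\Theta_\gamma$ defines a local subsystem there. At each crossing, Claims~(\ref{blocks}) and~(\ref{local}) show that the loops around the other lines fix it pointwise. Thus it is a local subsystem of $\Theta$ on a whole neighborhood of $x^\vee$, minus the lines.

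This neighborhood contains a general line of $\Pi^\vee$. By Zariski's theorem the subsystem extends to all of $\Pi^\vee$ minus the lines. Its monodromy is non-trivial around $x^\vee$ and trivial around every other line. This is absurd, since $\Pi^\vee\setminus x^\vee$ is simply connected.

Hence $k=1$ and $\Gamma\subset S_N\times\{\pm1\}$. By (\ref{sandwich}), $L/IL$ is a subquotient of $\ZZ/N$. So it is cyclic, and so is $D(X)$. An element $-w$ of $\Gamma$ would act on $L/IL$ both trivially and as $-1$, which is impossible because $e>2$. Thus $\Gamma\subset S_N$.\qed

\section{The surface}

\begin{prp}\label{surface}
There are a $K3$ or abelian surface $S$, a base point free divisor $H$ on $S$ with $H^2=N$, and an identification $P=|H|$ such that:
\begin{itemize}
\item[(1)] $S\to P^\vee$ is birational onto its image.
\item[(2)] $V$ is isomorphic to the variation $V'$ given by the vanishing cohomology of the smooth curves in $|H|$.
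\item[(3)] $H^2(S;\QQ)$ is the direct sum of $\QQ H$, the span of the curves contracted by $H$, and a Hodge structure isomorphic to $T_\QQ$.
\end{itemize}
\end{prp}

\subsection{A curve in each fiber}

Let $G'\to G$ be the $N$-sheeted cover defined by $\Gamma\subset S_N$. Since $\Lambda$ is absolutely irreducible, $\Gamma$ is doubly transitive. Hence $G'$ is irreducible and there are no intermediate covers. A general point of $G'$ is a pair $(\ell,\lambda)$, where $\lambda\in\Lambda$ is one of the $N$ weights in the orbit of the first fundamental weight.

The class $\lambda$ is of type $(1,1)$. So a fixed multiple of it is represented by a line bundle on $X_\ell$ that is topologically trivial on the smooth fibers. By the global invariant cycle theorem these bundles can be chosen in an algebraic family over an open subset of $G'$. Restricting to fibers and applying an isogeny $\cA^\vee\to\cA$ we get a rational map
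$$s\colon\{(\ell,\lambda,p)\mid p\in\ell\}\dashrightarrow\cA,\qquad s(\ell,\lambda,p)\in\cA_p.$$
Distinct weights give distinct sections over $\ell$, because a line bundle that is torsion on the generic fiber of $X_\ell$ has class zero in $\HH_\ell$. For general $p$ let $G'_p$ be a smooth projective model of the preimage of $G_p$, which is irreducible by Proposition~(\ref{irred}). We get a non-constant map $s_p\colon G'_p\to\cA_p$. The map of local systems $s_p^*\colon V_p\to H^1(G'_p;\QQ)$ is non-zero, hence injective.

\begin{lmm}\label{curve}
The image of $s_p$ is a curve.
\end{lmm}

\begin{proof}
The permutation representation is $\QQ\oplus\Lambda$. So $H^2(G_p';\QQ)$ is the sum of $IH^2(G_p,\Lambda)$ and of a subspace spanned by divisor classes. Apply the decomposition theorem to the projection $Bl_pP\to G_p$, with coefficients in $V$. We get that $IH^2(G_p,\Lambda)$ is a subquotient of $IH^3(Bl_pP,V)$, compatibly with monodromy as $p$ varies in an open set. Since $V$ is a local system near $p$, blowing up $p$ changes the cohomology only in even degrees. Thus $IH^3(Bl_pP,V)=IH^3(P,V)$, and $IH^2(G_p,\Lambda)$ has trivial monodromy.

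It follows that the map $\bigwedge^2V_p\to IH^2(G_p,\Lambda)$ induced by $s_p^*$ factors through the coinvariants of $\bigwedge^2V$. These are spanned by $\theta$, which has type $(1,1)$. Hence every holomorphic $2$-form on $\cA_p$ pulls back to zero.
\end{proof}

\subsection{Tangent directions}

We have $\operatorname{Lie}\cA_p=T_p^*P$. So the tangent line to the curve $s_p(G_p')$ at $s(\ell,\lambda,p)$ determines a hyperplane $\kappa(\ell,\lambda,p)$ of $P$ through $p$.

\begin{lmm}\label{gauss}
The hyperplane $\kappa$ contains $\ell$ and does not depend on $p\in\ell$. The closure of the image of $\kappa\colon G'\dashrightarrow P^\vee$ is a non-degenerate surface $Y$ of degree $N$, and $G'$ is birational to $\{(y,\ell)\in Y\times G\mid\ell\subset y\}$.
\end{lmm}

\begin{proof}
Locally $s$ lifts to $T^*P$, and so defines a $1$-form $\beta$ on the universal line over $G'$. Translation by $s$ changes the pull-back of $\sigma$ by the pull-back of $\pm d\beta$. Hence $d\beta$ is a regular $2$-form on a smooth projective model of the universal line. The latter is a $\PP^1$-bundle, so $d\beta$ comes from a $2$-form $\omega$ on $G'$.

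Write the tangent space to $G'$ at a general point as $\operatorname{Hom}(\hat\ell,\CC^{n+1}/\hat\ell)$. The tangent space to $G'_p$ is the subspace $A_p$ of maps vanishing on $\hat p$. Let $w\in A_p$, and let $w'$ be a tangent vector to the universal line that moves $p$ in the direction $v$. Then
\begin{equation}\label{pair}
d\beta(w,w')=ds_p(w)(v).
\end{equation}
In particular $\omega$ vanishes on each $A_p$. Therefore $\omega=\epsilon\otimes B$, where $\epsilon$ is an area form on $\hat\ell^\vee$ and $B$ is a symmetric form on $\CC^{n+1}/\hat\ell$. By (\ref{pair}) the map $ds_p$ is $B$, up to a scalar. So $B$ has rank one by Lemma~(\ref{curve}), and $\kappa$ is the hyperplane through $\ell$ defined by $\ker B$. This proves the first assertion.

The map $\kappa$ is constant on the fibers of $s_p$, so $d\kappa$ kills $A_p\cap\ker\omega$. As $p$ varies on $\ell$ these spaces span $\ker\omega$, which has dimension $2n-4$. This is also the dimension of the family of lines in a hyperplane. Hence $Y$ is a surface and $G'$ dominates the incidence variety in the statement. If $Y$ were degenerate, the tangent lines to $s_p(G'_p)$ would lie in a hyperplane of $T^*_pP$, and $s_p^*$ would not be injective. Since $n\ge3$ we get $\deg Y>1$. The incidence variety has degree $\deg Y$ over $G$, and $G'\to G$ has no intermediate covers. The lemma follows.
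\end{proof}

\subsection{Proof of Proposition~(\ref{surface})}

Let $\widetilde S\to Y$ be a desingularization, and let $C=C_p\subset\widetilde S$ be the pull-back of the hyperplane section of $Y$ given by a general $p\in P$. Then $C$ is nef and $C^2=N\ge7$. By Lemma~(\ref{gauss}), $G'_p$ is birationally a $\PP^{n-2}$-bundle over $C$. So $s_p^*$ embeds $V_p$ in $H^1(C;\QQ)=V'_p\oplus H^1(\widetilde S;\QQ)$. Apply Subsection~(\ref{radon}) to the intersection complex of $Y$. We get that $V'$ is irreducible, hence $V\cong V'$.

Next compute $IH^2$ of the universal hyperplane section of $Y$ by means of its two projections. This gives
$$IH^2(Y)\oplus\QQ\cong IH^1(P,V')\oplus\QQ^2\cong T_\QQ\oplus\QQ^2.$$
Thus Items~(2) and~(3) hold for $\widetilde S$, and $p_g(\widetilde S)=1$. In particular $\widetilde S$ is not ruled, so its irregularity $q$ is at most $2$. The genus of $C$ is $g=n+q$. Let $K$ be the effective canonical divisor. By Kawamata--Viehweg vanishing,
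\begin{equation}\label{adjoint}
h^0(K+C)=(2-q)+(g-1)=n+1\le h^0(C).
\end{equation}
So $P=|C|$ and $K$ is contained in the base locus of $|K+C|$. Let $S$ be the minimal model of $\widetilde S$ and $K_0$ the pull-back of $K_S$.

\begin{clm}
$\delta:=K\cdot C$ is zero.
\end{clm}

\begin{proof}
Suppose that $\delta>0$. The bundle $\cO_C(C)$ is special, has at least $n=g-q$ sections, and defines a birational map. So $C$ is not hyperelliptic. Riemann--Roch gives $h^0(\cO_C(K))\ge\delta+1-q$, and Clifford's theorem gives $\delta<2q$. Thus either $q=1$ and $\delta=1$, or $q=2$ and $\delta\le3$. Also $K_0\cdot C\le\delta$. We have $K_0^2=0$, by the Hodge index theorem if $q=1$ and because $\chi(\cO_S)=0$ if $q=2$. Hence $S$ is properly elliptic or abelian.

Suppose that $S$ is properly elliptic, with general fiber $F$, base of genus $b$, and multiple fibers of multiplicities $m_i$. Then $C\cdot F\ge3$ because $\widetilde S\to Y$ is birational, and
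$$K_0\equiv\Big(2b-q+\sum(1-1/m_i)\Big)F.$$
If $q=1$ then $b=1$ and $K_0\cdot C\ge3$. If $q=b=2$ then $K_0\cdot C\ge6$. If $q=2$ and $b=1$, then $S$ is the quotient of the product of a curve and an elliptic curve by a finite group acting on the latter by translations. An abelian cover cannot have exactly one branch point, so there are at least two multiple fibers. Hence $\sum(1-1/m_i)\ge1$, with equality only for two double fibers, in which case $C\cdot F$ is even. So $K_0\cdot C>3$. Each case contradicts $K_0\cdot C\le\delta$.

Suppose that $S$ is abelian. Take a point of $K$ lying on no curve contracted by $C$. By Reider's theorem \cite{Re} there is an effective divisor $E$ through it with $C\cdot E=1$ and $E^2=0$. Write $C=C'-\sum m_iE_i$ and $E=E'-\sum b_iE_i$, where $C',E'$ are pulled back from $S$ and the $E_i$ are the total exceptional classes. Then $m_i\ge0$ and $\sum m_i=\delta$, so $M:=\sum m_i^2\le9$. Also $E'^2=\sum b_i^2$. If $E'^2=0$ then $E=E'$ is a sum of parallel elliptic curves, and a general translate of one of them has degree $1$ on $C$. This is impossible. Otherwise $E'^2\ge2$, and the Hodge index and Cauchy--Schwarz inequalities give
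$$1=C\cdot E\ge\sqrt{E'^2}\,\big(\sqrt{N+M}-\sqrt M\big)\ge\sqrt2\,(4-3),$$
a contradiction.
\end{proof}

By the claim and the Hodge index theorem $K_0\equiv0$. Since $p_g=1$, the surface $S$ is $K3$ or abelian. The exceptional curves of $\widetilde S\to S$ lie in $K$ and so have degree zero on $C$. Hence $C$ is the pull-back of a divisor $H$ on $S$, which has the required properties.\qed

\section{Proof of Theorem~(\ref{main})}

We have $N=2n-2$ if $S$ is a $K3$ surface and $N=2n+2$ if $S$ is abelian. By Proposition~(\ref{typeA}), $D(X)$ is cyclic and $e\mid N$. If $S$ is a $K3$ surface, Item~(3) of Proposition~(\ref{surface}) gives $b_2(X)\le23$. So we may assume from now on that
\begin{itemize}
\item[(a)] $S$ is abelian, or
\item[(b)] $S$ is a $K3$ surface and $b_2(X)=23$.
\end{itemize}
We must show that $X$ is a deformation of $\Kum_n$ in case (a) and of $(K3)^{[n]}$ in case (b).

\subsection{The polarized abelian scheme}

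In both cases $S$ has Picard number one, by Item~(3) of Proposition~(\ref{surface}). In case (b), $H$ is very ample by \cite{SD}. In case (a) with $n\ge4$, it is very ample by \cite{Re}. In case (a) with $n=3$ it has type $(1,4)$, since a system of type $(2,2)$ is not birational. As the period of $X$ is very general, $(S,H)$ is then general in its moduli space, and $S\to P^\vee$ is an immersion except at finitely many pinch points \cite[\S2]{BLS}.

In all cases the singular members of $|H|$ form an irreducible hypersurface, and the singular members of a general pencil have one node. They are irreducible because $S$ has Picard number one. This hypersurface is $\Delta$, since each of the two is the locus where $V\cong V'$ has non-trivial local monodromy. By Lefschetz theory the vanishing cycles are primitive, are conjugate up to sign, and generate
$$J:=\ker\big(H_1(C;\ZZ)\to H_1(S;\ZZ)\big).$$
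Let $\theta'$ be the intersection form on $J$. It is principal in case (b). In case (a) it has type $(1,\dots,1,d_1,d_2)$, where $(d_1,d_2)$ is the type of $H$. Since $n\ge3$, it is indivisible in both cases. Write $H=dH_0$ in $H^2(S;\ZZ)$, with $H_0$ primitive.

\begin{lmm}\label{lattice}
The polarized integral variations $(V_\ZZ^\vee,\theta)$ and $(J,\theta')$ are isomorphic. Moreover $e$ divides $H_0^2$.
\end{lmm}

\begin{proof}
By Item~(2) of Lemma~(\ref{integral}), $V_\ZZ^\vee$ is generated by the monodromy orbit of a primitive vector $v$ spanning $(\rho-1)V^\vee$. Scale the isomorphism $V^\vee\cong J_\QQ$ so that $v$ is a vanishing cycle. Then $V_\ZZ^\vee=J$. We have $\theta=c\,\theta'$, and $c$ is a positive integer because $\theta'$ is indivisible.

A class $t\in H^\perp\subset H^2(S;\ZZ)$ restricts to zero on every curve of a general pencil $\ell$. So it comes from $H^1_c(\ell^0,H^1(C;\ZZ))$, and it defines an element of $\cN$. This element is monodromy invariant, hence lies in $\cN\cap T_\QQ\subset T$, see (\ref{both}). The form $\langle,\rangle$ was defined using $\theta^{-1}$, so on these elements it is $\pm1/c$ times the intersection form of $S$. Now $H^\perp$ contains a hyperbolic plane and $T$ is integral by (\ref{isom}). Therefore $c=1$. Finally $H^\perp$ embeds in $T$ with finite index, so $|D(X)|$ divides its discriminant $H_0^2$.
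\end{proof}

\subsection{The torsor}

Let $X'\to P$ be the moduli space of semistable sheaves on $S$ with Mukai vector $(0,H,0)$ in case (b). In case (a) let it be a fiber of the Albanese map of that moduli space. The fiber $X'_p$ over a smooth curve $C$ is $\operatorname{Pic}^{g-1}(C)$ in case (b), and a fiber of $\operatorname{Pic}^{g-1}(C)\to S$ in case (a). By Lemma~(\ref{lattice}) both $X_p$ and $X'_p$ are torsors under $\cA_p$. Let $M$ be the line bundle on $X$ with class $\mu$, and let $M'$ be the line bundle on the smooth part of $X'\to P$ given by the theta divisor. Both have class $\theta$ on the fibers.

\begin{lmm}
$X$ and $X'$ are birational.
\end{lmm}

\begin{proof}
Let $\cT_p$ be the set of $\cA_p$-equivariant isomorphisms $X_p\to X'_p$ that pull $M'$ back to $M$. It is a torsor under $\ker(\cA_p\to\cA_p^\vee)\cong V_\ZZ/\theta(V_\ZZ^\vee)$. These sets form a finite \'etale cover $\cT$ of the locus where both fibrations are smooth. We show that $\cT$ is unramified along $\Delta$.

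By the Picard--Lefschetz formula $(\rho-1)V_\ZZ=\ZZ\,\theta(v)$. So $\rho$ acts trivially on $V_\ZZ/\theta(V_\ZZ^\vee)$, and it suffices to find one section of $\cT$ over a small punctured disc $B^*$ transverse to $\Delta$ at a general point. The vector $\theta(v)$ is primitive in $V_\ZZ$, because the conjugates of $v$ generate $V_\ZZ^\vee$ and $\theta$ is indivisible. Hence $H^1(B^*,V_\ZZ)=V_\ZZ/\ZZ\theta(v)$ is torsion-free.

Both families have sections over the full disc, and we use them to identify both with $\cA$ over $B^*$. Then $M'\otimes M^{-1}$ is a section of $\cA^\vee$ which extends to the N\'eron model. Its class in $H^1(B^*,V_\ZZ)$ is therefore torsion, hence zero. So it lifts to a section of $\operatorname{Lie}\cA^\vee=\operatorname{Lie}\cA$, and hence to a section of $\cA$. Translation by this section, or by its opposite, is a section of $\cT$ over $B^*$.

Thus $\cT$ extends to an \'etale cover of the complement of a subset of codimension at least $2$ in $P$. Such a cover is trivial, and a section of it is a birational map $X\dashrightarrow X'$.
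\end{proof}

Suppose that $d\ge2$. By Lemma~(\ref{lattice}) we have $H_0^2\ge8$. Then $X'$ is a singular symplectic variety which is locally factorial and terminal \cite{KLS,PR}. Such a variety is not birational to an irreducible symplectic manifold \cite{Na,BL}, a contradiction. (In the situation of Items~(1) and~(2) of Corollary~(\ref{cor}) this step is not needed, since $e=H^2$ divides $H_0^2$.)

Hence $H$ is primitive. Then $X'$ is smooth, and it is a deformation of $\Kum_n$ in case (a) and of $(K3)^{[n]}$ in case (b) \cite{Yo}. Birational irreducible symplectic manifolds are deformation equivalent \cite{Hu}. This proves Theorem~(\ref{main}).\qed

\subsubsection*{Comments}

The hypothesis on $e$ enters twice in Section~(\ref{group}). The bound $e\ge5$ singles out root systems of type $A$, and the bound $e\ge7$ is used in Claim~(\ref{blocks}). If Item~(2) of Theorem~(\ref{main}) held with $b_2(X)<23$, then by Proposition~(\ref{surface}) the smooth fibers of $f$ would be isogenous to the Jacobians of the hyperplane sections of a singular $K3$ surface. We have not excluded this.

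\end{document}
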